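\documentclass{article}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}

\newtheorem{Def}{Definition}[section]
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Rmk}[Def]{Remark}
\newtheorem{Cor}[Def]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\Hor}{\mathscr{H}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Riem}{\operatorname{Riem}}

\title{Divergence of the stress-energy tensor at chronology horizons\\ for all Hadamard states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hawking's chronology protection conjecture rests on the prediction that the renormalised stress-energy tensor of a quantum field blows up at the closed null geodesics, called fountains, from which a chronology horizon emanates. The evidence consists of computations in special states and of formal image sums. We prove the prediction for the Klein--Gordon field, for every Hadamard state and at every blue-shifted fountain of a smooth spacetime of dimension $d\geq3$. No symmetry or analyticity is assumed. The leading term is explicit and depends neither on the state nor on the mass. For an untwisted field with curvature coupling $\xi\geq0$, an observer reaching the fountain at proper time $t=0$ measures an energy density that tends to $-\infty$ like $-|t|^{-(d+2)/2}$. Following Lewandowski \cite{L2020}, we write the two-point function as a Hadamard series plus a regular part governed by a Cauchy problem for bisolutions. After a Penrose scaling, this Cauchy problem turns out to forget its initial data exponentially fast.
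\end{abstract}

\section{Introduction}

\subsection{Quantum fields near chronology horizons}

A spacetime may start from ordinary initial data and develop closed timelike curves later on. Hawking \cite{H1992} conjectured that the laws of physics prevent this and proposed vacuum polarisation as the mechanism. Light that runs along almost closed paths is blue-shifted on every circuit, so the vacuum fluctuations should build up without bound just before causality is lost.

To make this precise, let $(M,g)$ be a smooth time-oriented Lorentzian manifold of dimension $d=n+2\geq3$ and $\Sigma\subset M$ a closed acausal hypersurface. Its Cauchy development $D$ is open and globally hyperbolic, so quantum field theory on $D$ is well understood. The future Cauchy horizon $\Hor=I^+(\Sigma)\cap\partial D$ is a closed achronal topological hypersurface. Each of its points is the future endpoint of a generator, that is, of a past-inextendible null geodesic in $\Hor$ (see chapter 14 of \cite{O1983}). In Hawking's picture of a time machine, the generators spiral out of a closed one. The following definition contains this situation and also Misner space, where all generators are closed.

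\begin{Def}\label{DefFountain}
A closed null geodesic $\gamma\subset\Hor$ is a fountain if every neighbourhood $\mathcal U$ of $\gamma$ contains a neighbourhood $\mathcal U'$ such that all generators ending in $\mathcal U'$ lie in $\mathcal U$. It is blue-shifted if parallel transport once around $\gamma$ towards the future multiplies its tangent by $e^h$ with $h>0$.
\end{Def}

On a future Cauchy horizon, $h<0$ does not occur \cite{H1992}, so the second condition only removes the borderline case $h=0$. We ask whether the stress-energy tensor of every physically admissible state on $D$ is unbounded near such a fountain.

\subsection{Image sums, special states and Hadamard states}

Hiscock and Konkowski \cite{HK1982} found a divergence on Misner space for a state obtained by the method of images. Kim and Thorne \cite{KT1991} and Frolov \cite{F1991} did so for wormhole spacetimes, and Hawking \cite{H1992} and Klinkhammer \cite{K1992} extended the argument to general closed null geodesics. In the general case, one writes down a Hadamard singularity for each number of circuits and assumes that the rest of the two-point function is harmless.

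Krasnikov \cite{K1996} objected that this assumption had never been derived, and he gave two-dimensional examples with bounded stress-energy tensor. Sushkov \cite{S1997} found a four-dimensional example for a suitably twisted field, and Li and Gott \cite{LG1998} proposed a two-point function on Misner space with vanishing stress-energy tensor. These examples suggested that a careful choice of state might avoid the divergence. See \cite{V2003} for a review.

The strongest general result known to us is the theorem of Kay, Radzikowski and Wald \cite{KRW1997}. At certain points of any compactly generated horizon, the two-point function of a Hadamard state on $D$ differs from the local Hadamard series by an unbounded function of its two arguments. Hence point splitting cannot be performed on the horizon itself. This gives no information about the values on the diagonal, and thus about the stress-energy tensor inside $D$. Indeed, the theorem is compatible with a tensor that vanishes identically there \cite{CK1996}.

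For the inner horizons of stationary black holes, state-independent leading terms were established by Hollands, Wald and Zahn \cite{HWZ2020} and by Hintz and Klein \cite{HK2024}. They compare a given state with an explicit reference state and estimate the difference by classical decay results. We are not aware of a corresponding theorem for chronology horizons, where in general there is neither a symmetry nor a reference state.

\subsection{This work}

We prove that the divergence occurs at every blue-shifted fountain and for every Hadamard state on $D$. Along a curve reaching $\gamma$ from $D$ at $t=0$, Theorem \ref{MainTheorem} gives
\begin{align*}
 \langle T\rangle=\big(-C+o(1)\big)\,|t|^{-\frac{d+2}{2}}\;\dot\gamma^\flat\otimes\dot\gamma^\flat .
\end{align*}
The constant $C$ is an explicit series, and it is positive for untwisted fields with $\xi\geq0$. Its terms are the ones predicted by the formal image sums. What is new is the proof that everything else is of lower order, whatever the state. In particular, such a spacetime cannot solve the semiclassical Einstein equation. We make no claim about horizons without a blue-shifted fountain, or about quantum gravity.

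The method comes from Lewandowski's construction of Hadamard bisolutions \cite{L2020}. There, the singular part is fixed locally by a Hadamard series, and the regular part is transported through the spacetime by a Cauchy problem on the square of a Cauchy hypersurface. We run this Cauchy problem all the way to the horizon. Penrose's plane wave limit \cite{P1976} turns a conical neighbourhood of the past of $\gamma$ into an asymptotically stationary spacetime with compact cross-section, in which $\gamma$ lies at infinite time. Plane wave limits have been applied to vacuum polarisation before \cite{HS2008}. The comparison with a reference bisolution follows the strategy of \cite{HWZ2020}, except that our reference solves only the limiting equation.

Section 2 collects the facts about Hadamard series and fountains that we need and treats the plane wave prototype. In section 3, we compare the geometry and the local parametrices with those of the prototype. Section 4 proves decay, first for solutions and then for bisolutions, and deduces the main theorem. An energy estimate is deferred to the Appendix.

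\section{Preliminaries}

The signature is $(-,+,\dots,+)$. Let $E\to M$ be a real Riemannian vector bundle with a metric connection $\nabla$, and let
\begin{align*}
 P=\Box+m^2+\xi\,\mathrm{scal},\qquad \Box=-\tr_g\nabla^2,\qquad m^2,\xi\in\R .
\end{align*}
The ordinary real scalar field corresponds to the trivial line bundle. For kernels, $P_{(1)}$ and $P_{(2)}$ denote the action on the first and second argument. The letter $C$ stands for constants that may change from line to line.

\subsection{Hadamard series and renormalisation}

Near the diagonal, let $\sigma$ be the squared geodesic distance, taken positive for spacelike pairs, and let $\sigma_+$ indicate the usual boundary value. The real part of the Hadamard series, truncated at order $N$, reads
\begin{align}\label{HadamardSeries}
 H=c_d\,\mathrm{Re}\big(U\sigma_+^{-n/2}+V\log\sigma_+\big),\qquad c_d=\frac{\Gamma(n/2)}{4\pi^{d/2}} .
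\end{align}
We use the following standard facts \cite{KW1991,R1996,SV2001,L2020}.
\begin{itemize}
\item[(H1)] $U\sigma^{-n/2}+V$ is a sum of numerical multiples of $U_k\sigma^{k-n/2}$ for $0\leq k\leq N$. For odd $d$, $V=0$, and for even $d$, $V$ consists of the terms with $k\geq n/2$. The leading term is $U_0\sigma^{-n/2}$ with $U_0=\Delta^{1/2}\Pi$, where $\Delta$ is the van Vleck determinant and $\Pi$ the parallel transport. Each further Hadamard coefficient $U_k$ is a weighted integral of $PU_{k-1}$ along the connecting geodesic, and all $U_k$ are symmetric.
\item[(H2)] Given $\nu$, for large $N$ we have $P_{(i)}H=a_i+b_i\,\beta(\sigma)$. Here $\beta\in C^{\nu+1}(\R)$ is a fixed function, and $a_i,b_i$ are smooth expressions in $\sigma$, the $U_k$, the coefficients of $P$ and their derivatives. If $PU_0=0$, then $U_k=0$ for $k\geq1$ and $H$ is an exact bisolution.
\item[(H3)] Let $S$ be the real part of the two-point function of a Hadamard state on $D$. Then $S$ is a bisolution, and it is smooth near pairs that are not causally related. Given $\nu$, for large $N$ the difference $S-H$ is of class $C^\nu$ near the diagonal.
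\end{itemize}
Such states exist for every $P$ as above, see for instance \cite{FS2025}. They need not be quasifree, and (H3) is all that we use about them.

Write $[\,\cdot\,]$ for the coincidence limit followed by the trace over $E$. Put $\Phi=[S-H]$ and let $\Psi$ be the symmetric part of $[\nabla_{(1)}\nabla_{(2)}(S-H)]$. The renormalised observables are
\begin{align}\label{Renormalised}
 \langle\phi^2\rangle=\Phi+t_0,\qquad
 \langle T\rangle=\Psi-\tfrac12 g\,(\tr_g\Psi+m^2\Phi)+\xi\,(\mathrm{Ein}-g\Box-\nabla^2)\Phi+t_2 ,
\end{align}
where $\mathrm{Ein}$ is the Einstein tensor. The local terms $t_0,t_2$ contain the renormalisation freedom and the correction ensuring conservation \cite{M2003}. They are smooth on all of $M$.

\subsection{Fountains}

From now on, $\gamma$ is a blue-shifted fountain and $\lambda:=e^{-h}\in(0,1)$. Since $\Hor$ is achronal, $\gamma$ is an embedded circle without conjugate points. We choose an affine parameter $u\in(-\infty,0)$ such that $u\mapsto\lambda u$ describes one circuit:
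\begin{align*}
 \gamma(\lambda u)=\gamma(u),\qquad \dot\gamma(\lambda u)=\lambda^{-1}\dot\gamma(u).
\end{align*}
The tangent field $\ell:=|u|\dot\gamma$ is periodic and satisfies $\nabla_\ell\ell=-\ell$. The Jacobi fields in the Euclidean rank $n$ bundle $\dot\gamma^\perp/\R\dot\gamma$ form a space of dimension $2n$. The monodromy $(\mathcal MZ)(u):=Z(\lambda u)$ acts on this space and multiplies the Wronskian form by $\lambda$.

\begin{Lem}\label{JacobiTensor}
There are Jacobi fields $J=(J_1,\dots,J_n)$ with vanishing mutual Wronskians, linearly independent at every point, such that $J(\lambda u)=J(u)\Lambda$ for a constant matrix $\Lambda$ whose eigenvalues have modulus at least $1$.
\end{Lem}

\begin{proof}
The eigenvalues of $\mathcal M$ come in pairs $\mu,\lambda/\mu$. Hence the number $n_+$ of those with $|\mu|\geq1$ is at most $n$. We first show that $n_+=n$.

Regard $\gamma$ as a periodic orbit of the null geodesic flow on the bundle of null directions. The linearised return map acts by $Z\mapsto Z(\lambda\,\cdot)$ on the Jacobi fields of null variations, modulo those tangent to $\gamma$. On the hyperplane $g(Z,\dot\gamma)=0$ it is $\mathcal M$, and on the quotient it is multiplication by $\lambda$. By the centre-unstable manifold theorem (Theorem III.7 of \cite{S1987}), all points whose backward orbit stays close to the fixed point therefore lie on a $C^1$-manifold of dimension $n_+$.

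The directions of generators form a closed set. Over $\gamma$, this set contains only the direction of $\gamma$, because a broken null geodesic cannot lie in an achronal set. So generators that stay near $\gamma$ also stay near the periodic orbit. By Definition \ref{DefFountain}, a neighbourhood of $\gamma$ in $\Hor$ is then covered by the $C^1$-image of a manifold of dimension $n_++1$. As $\Hor$ is a topological manifold of dimension $n+1$, we get $n_+\geq n$.

Let $J_1,\dots,J_n$ be a basis of the real spectral subspace belonging to $|\mu|\geq1$. No two of these eigenvalues have product $\lambda$, so the Wronskians vanish.

Suppose that a non-zero $Z$ in this subspace vanishes at $u_0$. As $u\to-\infty$, we have $|Z|+|u||\dot Z|=O(|u|^{1/4})$, and periodicity gives $\Riem(\cdot,\dot\gamma)\dot\gamma=O(u^{-2})$. Let $Z^*$ equal $Z$ for $u\leq u_0$ and $0$ otherwise. Its index form
\begin{align*}
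 I(Z^*)=\int\Big(|\dot Z^*|^2-\big\langle\Riem(Z^*,\dot\gamma)\dot\gamma,Z^*\big\rangle\Big)\,du
\end{align*}
converges, and it vanishes by integration by parts. For a compactly supported field $Z'$ with $Z'(u_0)=-\dot Z(u_0)\neq0$, we find $I(Z^*+tZ')=-2t|\dot Z(u_0)|^2+O(t^2)$, which is negative for small $t>0$. Cutting off over one circuit in the far past preserves this sign. Thus $\gamma$ has conjugate points, a contradiction.
\end{proof}

Let $G(u)=\big(\langle J_i,J_j\rangle\big)$ be the Gram matrix, with inverse $(G^{ij})$. Then $G(\lambda u)=\Lambda^tG(u)\Lambda$. Since $\|\Lambda^{-k}\|$ grows at most polynomially in $k$, the integral
\begin{align}\label{DefB}
 B(u):=\int_u^0G(u')^{-1}du'
\end{align}
converges. It is positive definite and satisfies $B(\lambda u)=\lambda\Lambda^{-1}B(u)(\Lambda^{-1})^t$. Finally, fix a parallel orthonormal frame $e(u)$ of $E$ along $\gamma$, and let the orthogonal matrix $O$ be its holonomy, $e(\lambda u)=e(u)O$.

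\subsection{The prototype}

On $\widetilde\X:=\{(u,v,x)\in\R\times\R\times\R^n\mid u<0,\ v<0\}$, consider the plane wave metric and the isometry
\begin{align*}
 g_0:=-2\,du\,dv+G_{ij}(u)\,dx^idx^j,\qquad \Theta(u,v,x):=(\lambda u,\lambda^{-1}v,\Lambda^{-1}x),
\end{align*}
with $\partial_u,\partial_v$ future directed. The prototype is the quotient $\X$ of $\widetilde\X$ by $\Theta$. It carries the flat bundle whose sections are the vector-valued functions with $f\circ\Theta=O^{-1}f$, and the operator $P_0:=\Box_{g_0}$. A direct computation gives
\begin{align}\label{Rosen}
 P_0f=(\det G)^{-1/4}\big(2\partial_u\partial_v-G^{ij}\partial_i\partial_j\big)\big((\det G)^{1/4}f\big).
\end{align}
The dilations $\delta_\e(u,v,x):=(u,\e^2v,\e x)$ commute with $\Theta$ and multiply $g_0$ by $\e^2$. We put
\begin{align*}
 \varrho:=uv,\qquad \tau:=-\log\varrho,\qquad w:=|v|B(u),\qquad r^2:=\tfrac12x^tw^{-1}x,\qquad Y_1:=u\partial_u,\qquad Y_2:=v\partial_v .
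\end{align*}
The functions $\varrho,\tau,r$ and the vector fields $Y_1,Y_2$ descend to $\X$. So does $w$, regarded as a metric on the span of the $dx^i$. The set $K:=\{\tau=0,\ r\leq2\}\subset\X$ is a compact disc bundle over a circle. The dilations identify $\{r\leq2\}$ with $\R\times K$, where they act as translations in $\tau$.

\begin{Lem}\label{PrototypeGeometry}
For $g_0$, the gradient of $\tau$ is timelike, and so is the gradient of $r$ on $\{r=2\}$. There, both functions increase towards the future. Moreover, there is $c\in(0,1]$ with
\begin{align}\label{Weight}
 cw\leq\varrho\,G^{-1}\leq Cw,\qquad Y_1w=\varrho\,G^{-1},\qquad Y_2w=w .
\end{align}
\end{Lem}

\begin{proof}
We have $g_0(d\varrho,d\varrho)=-2\varrho$ and $\partial_v\tau>0$. With $\psi:=\frac12x^tB^{-1}x$, the set $\{r\leq2\}$ is $\{\psi+4v\leq0\}$. From $\dot B=-G^{-1}$ we obtain $G^{ij}\partial_i\psi\,\partial_j\psi=2\partial_u\psi$. Hence $d(\psi+4v)$ has squared length $-6\partial_u\psi$, which is negative for $x\neq0$, and it is positive on $\partial_v$. The inequalities in (\ref{Weight}) hold because $B$ and $|u|G^{-1}$ transform in the same way under $u\mapsto\lambda u$. The identities follow from (\ref{DefB}).
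\end{proof}

Any two points $p,p'\in\widetilde\X$ are joined by a unique geodesic of the plane wave $(-\infty,0)\times\R\times\R^n$. With $A:=B(u)-B(u')$, its squared length and van Vleck determinant are (compare \cite{HD2012})
\begin{align}\label{WorldFunction}
 \sigma_0=(u'-u)\Big(2(v-v')+(x-x')^tA^{-1}(x-x')\Big),\qquad
 \Delta_0=\frac{|u'-u|^n}{|\det A|\sqrt{\det G(u)\det G(u')}} .
\end{align}
Both extend smoothly to $u=u'$, since $(u'-u)A^{-1}$ does and is positive definite. As $\Delta_0$ depends on $u,u'$ only, $P_0\Delta_0^{1/2}=0$. So the Hadamard series has a single term, and
\begin{align*}
 H_0:=c_d\,\Delta_0^{1/2}\,\mathrm{Re}\,(\sigma_0)_+^{-n/2}
\end{align*}
is a symmetric bisolution on all of $\widetilde\X\times\widetilde\X$. It is the real part of the plane wave vacuum \cite{G1975}. Near the diagonal of $\X\times\X$, we evaluate it on nearby lifts.

For $p=\gamma(u)$ and $k\geq1$, let $\Delta_k:=\Delta_0(u,\lambda^ku)$. This is the van Vleck determinant of $(M,g)$ along $k$ circuits of $\gamma$ starting at $p$. Indeed, the Jacobi tensor vanishing at $u$ with unit derivative is $J(u')AJ(u)^t$. With $s_k:=2\sinh(kh/2)$, define
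\begin{align}\label{Coefficients}
 \mathcal A(p):=2c_d\sum_{k\geq1}\tr(O^k)\,\Delta_k^{1/2}\,s_k^{-n},\qquad
 \mathcal B(p):=2c_d\sum_{k\geq1}\tr(O^k)\,\Delta_k^{1/2}\,s_k^{-n-2}.
\end{align}

\begin{Prop}\label{ImageSum}
The series (\ref{Coefficients}) converge geometrically, and
\begin{align*}
 S_0(p,p'):=\sum_{k\in\mathbb Z}H_0(\Theta^kp,p')\,O^k
\end{align*}
defines a bisolution on $\X$ with $\delta_\e^*S_0=\e^{-n}S_0$. It is smooth near pairs of distinct points with equal $\tau$, and $S_0-H_0$ is smooth near the diagonal. Let $\Phi_0$ and $T_0$ be obtained from $S_0-H_0$ as in (\ref{Renormalised}), with $g_0$, $m=0$ and no local terms. Then at $x=0$
\begin{align}\label{PrototypeValues}
 \Phi_0=\mathcal A\,(2\varrho)^{-n/2},\qquad
 v^2\,T_0(\partial_v,\partial_v)=-\frac{n(n+2)}{4}\,(\mathcal B+\xi\mathcal A)\,(2\varrho)^{-n/2}.
\end{align}
\end{Prop}

\begin{proof}
By symmetry and $\Theta$-invariance of $H_0$, it suffices to control $H_0(p,\Theta^kp')$ for $k\to+\infty$. Put
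\begin{align*}
 A_k:=B(u)-B(\lambda^ku'),\qquad
 b_k:=2(v-\lambda^{-k}v')+(x-\Lambda^{-k}x')^tA_k^{-1}(x-\Lambda^{-k}x').
\end{align*}
Whenever $u<\lambda^ku'$ and $b_k>0$, (\ref{WorldFunction}) gives
\begin{align}\label{ImageTerm}
 H_0(p,\Theta^kp')=c_d\big(\det G(u)\det G(u')\big)^{-1/4}|\det\Lambda|^{-k/2}(\det A_k)^{-1/2}\,b_k^{-n/2}.
\end{align}
On compact sets, $A_k\to B(u)$ and $\lambda^kb_k\to2|v'|>0$ with all derivatives. Since $|\det\Lambda|\geq1$, the terms with large $k$ are smooth and $O(\lambda^{kn/2})$ with all derivatives. This proves convergence. The transformation laws under $\Theta$ and $\delta_\e$ are read off term by term.

Distinct points of $\widetilde\X$ with equal $\tau$ have $\sigma_0>0$. Indeed, $u<u'$ forces $v>v'$, while $u=u'$ forces $v=v'$ and $x\neq x'$. This gives the two smoothness statements.

At $x=x'=0$ and $p=p'$, the term (\ref{ImageTerm}) equals $c_d\Delta_k^{1/2}(2\varrho s_k^2)^{-n/2}$, and the terms $\pm k$ contribute equally. This yields $\Phi_0$. The field $\partial_v$ is null and parallel, and it annihilates the curvature. Therefore
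\begin{align*}
 T_0(\partial_v,\partial_v)=[\partial_v\partial_{v'}(S_0-H_0)]-\xi\,\partial_v^2\Phi_0 .
\end{align*}
The term (\ref{ImageTerm}) depends on $v,v'$ through $(v-\lambda^{-k}v')^{-n/2}$. At $v=v'$, the operator $v^2\partial_v\partial_{v'}$ thus multiplies it by $-\frac14n(n+2)s_k^{-2}$. Moreover, $v^2\partial_v^2\Phi_0=\frac14n(n+2)\Phi_0$.
\end{proof}

\section{Local comparison}

\subsection{The scaling region}

We now introduce coordinates in which $P$ is a perturbation of the prototype. They are a periodic version of the null Fermi coordinates of \cite{BFW2006}. Choose a null vector field $L$ along $\gamma$ with $g(L,\dot\gamma)=-1$ and $L(\lambda u)=\lambda L(u)$. Represent the $J_i$ by vectors orthogonal to $\dot\gamma$ and $L$. The map
\begin{align*}
 (u,v,x)\longmapsto\exp_{\gamma(u)}\big(zL+x^iJ_i\big),\qquad z:=v+\tfrac14x^t\dot Gx,
\end{align*}
is $\Theta$-invariant and provides coordinates on a tubular neighbourhood of $\gamma=\{v=0,\ x=0\}$. We extend the frame $e$ by parallel transport along the radial geodesics. Sections of $E$ then become functions with $f\circ\Theta=O^{-1}f$.

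\begin{Prop}\label{PenroseLimit}
On compact sets, the metrics $g_\e:=\e^{-2}\delta_\e^*g$ and the operators $P_\e:=\e^2\delta_\e^*P$ extend smoothly to $\e=0$, with values $g_0$ and $P_0$.
\end{Prop}

\begin{proof}
Use the coordinates $(u,z,x)$ and give $x$ weight $1$ and $z$ weight $2$. Let $O_j$ denote terms of weight at least $j$, and put $Z=zL+x^iJ_i$. The field $\partial_u$ is the Jacobi field along $t\mapsto\exp(tZ)$ with initial data $\dot\gamma$ and $\nabla_uZ$. Since $g(\dot\gamma,\nabla_uZ)=0$, its Taylor expansion gives
\begin{align*}
 g_{uu}&=g(\nabla_uZ,\nabla_uZ)-g\big(\Riem(Z,\dot\gamma)\dot\gamma,Z\big)+O_3=|\dot Jx|^2+\langle\ddot Jx,Jx\rangle+O_3=\tfrac12x^t\ddot Gx+O_3,\\
 g_{ui}&=\langle\dot Jx,J_i\rangle+O_2=\tfrac12(\dot Gx)_i+O_2,\qquad g_{uz}=-1+O_1,\qquad g_{ij}=G_{ij}+O_1 .
\end{align*}
The formula for $g_{ui}$ uses that the Wronskians vanish. The remaining components acquire positive powers of $\e$. So $g_\e$ is smooth up to $\e=0$, with limit
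\begin{align*}
 -2\,du\,dz+\tfrac12x^t\ddot Gx\,du^2+(\dot Gx)_i\,dx^i\,du+G_{ij}\,dx^idx^j=g_0 .
\end{align*}
The $u$-component of the connection form vanishes on $\gamma$, so the pullback of this form is $O(\e)$. The potential of $P_\e$ is $O(\e^2)$.
\end{proof}

For large $\tau_0>0$, we regard
\begin{align*}
 \RR:=\{\tau\geq\tau_0,\ r\leq2\}\cong[\tau_0,\infty)\times K
\end{align*}
as a subset of $M$ whose closure is $\RR\cup\gamma$. All derivatives and norms on $\RR$ refer to this product structure. We put
\begin{align*}
 \hat g:=\varrho^{-1}g,\qquad \hat P:=\varrho^{1+n/4}P\varrho^{-n/4},
\end{align*}
and define $\hat g_0,\hat P_0$ in the same way. The latter are invariant under translations in $\tau$. Proposition \ref{PenroseLimit} says that, with all derivatives of the coefficients,
\begin{align}\label{Perturbation}
 \hat g-\hat g_0=O(e^{-\tau/2}),\qquad \hat P-\hat P_0=O(e^{-\tau/2}).
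\end{align}
In particular, for large $\tau_0$, the causal statements of Lemma \ref{PrototypeGeometry} also hold for $g$ on $\RR$. A past-inextendible causal curve starting in $\RR$ cannot leave through $\{r=2\}$. It cannot remain in a compact slab either, since $\tau$ has timelike gradient. So it stays in $\RR$ until it reaches the bottom $\{\tau=\tau_0\}$.

\begin{Prop}\label{Region}
If $\tau_0$ is large enough, then $\RR\subset D$, and distinct points of $\RR$ with equal $\tau$ are not causally related.
\end{Prop}

\begin{proof}
Choose a neighbourhood $\mathcal U$ of $\gamma$ that misses the bottom of $\RR$, and let $\mathcal U'$ be as in Definition \ref{DefFountain}. A generator ending in $\RR\cap\mathcal U'$ would have to stay in $\mathcal U$ and also to reach the bottom. Hence, after increasing $\tau_0$, the connected set $\RR$ lies in $I^+(\Sigma)\setminus\Hor$. It meets $I^-(\gamma)$, since the curve $v\mapsto(u,v,0)$ followed by $\gamma$ is a broken null geodesic. As $I^-(\Hor)\cap I^+(\Sigma)\subset D$, we obtain $\RR\subset D$.

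The bottom $F$ of $\RR$ is now a compact subset of $D$, and so is $J^-(F)\cap J^+(\Sigma)$. The latter therefore misses $\{\tau\geq\tau_1\}$ for some $\tau_1$. A causal curve between two points of $\RR$ with $\tau\geq\tau_1$ cannot meet $F$. So it stays in $\RR$, where $\tau$ is strictly monotone along it. Replacing $\tau_0$ by $\tau_1$ proves the claim.
\end{proof}

\subsection{Local parametrices}

For a kernel $S$, write $\hat S:=(\varrho\varrho')^{n/4}S$. Let
\begin{align*}
 \ZZ:=\{(p,p')\in\RR\times\RR\mid\tau(p)=\tau(p')\}
\end{align*}
be the set of pairs at equal time. By Proposition \ref{PenroseLimit} and smooth dependence of ordinary differential equations on parameters, there is a fixed neighbourhood of the diagonal of $K\times K$ on which the distance $\sigma_\e$ and the Hadamard coefficients of $P_\e$ are defined and smooth in $\e\in[0,\e_0]$. Let $\chi$ be a cut-off on $\X\times\X$ that is invariant under simultaneous dilations, equals $1$ near the diagonal, and is supported in the dilates of this neighbourhood. After increasing $\tau_0$, the product $\chi H$ is defined near $\ZZ$.

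\begin{Prop}\label{Parametrices}
Given $\nu$, for large $N$ the kernels $\hat P_{(i)}(\chi\hat H)-\hat P_{0,(i)}(\chi\hat H_0)$, $i=1,2$, are of class $C^\nu$ near $\ZZ$. Their derivatives up to order $\nu$ are $O(e^{-\tau/4})$ on $\ZZ$.
\end{Prop}

\begin{proof}
Pulling back by $\delta_\e$ with $\e=e^{-\tau/2}$ moves the question to $K\times K$. Let $H_\e,V_\e$ be the objects (\ref{HadamardSeries}) for $P_\e$. The rescaling multiplies $\sigma$ by $\e^{-2}$ and $U_k$ by $\e^{2k}$, so (H1) gives
\begin{align*}
 \e^n\delta_\e^*H=H_\e+c_d\log(\e^2)\,V_\e .
\end{align*}
Only $U_0$ survives at $\e=0$, hence $V_\e=O(\e)$ with all derivatives. By (H2), $P_{\e,(i)}H_\e$ is jointly of class $C^{\nu+1}$ in $\e$ and the two points. On the part of $K\times K$ where $\chi$ is not locally constant, $\sigma_0$ has a positive lower bound, so $H_\e$ is jointly smooth there for small $\e$. Consequently,
\begin{align*}
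 P_{\e,(i)}\big(\chi\,\e^n\delta_\e^*H\big)-P_{0,(i)}(\chi H_0)=O(\e|\log\e|)
\end{align*}
on $K\times K$, with derivatives up to order $\nu$. Finally, $\e|\log\e|\leq Ce^{-\tau/4}$.
\end{proof}

\section{Asymptotics of Hadamard two-point functions}

Near $\ZZ$, the parametrix $\chi H$ carries all singularities of a Hadamard state. What is left is a regular kernel that solves an inhomogeneous equation in each argument. We show that it converges to its counterpart in the prototype.

\subsection{Decay of solutions}

Let $\HH^\nu:=H^{\nu+1}(K)\oplus H^\nu(K)$. In terms of the Cauchy data $\mathbf f=(f,\partial_\tau f)$, the equation $\hat Pf=0$ reads
\begin{align*}
 \partial_\tau\mathbf f=\LL(\tau)\mathbf f ,
\end{align*}
and similarly with a $\tau$-independent operator $\LL_0$ for $\hat P_0$. By (\ref{Perturbation}), $\LL(\tau)-\LL_0\colon\HH^{\nu+1}\to\HH^\nu$ has norm $O(e^{-\tau/2})$. Causal curves can only leave through the boundary $\{r=2\}$, so the forward Cauchy problem is well posed without boundary conditions. We denote the evolution operators by $\E(\tau,\tau')$ and $\E_0(\tau-\tau')$ for $\tau\geq\tau'$. Transverse derivatives $\partial_x^jf$ are measured with the metric $w$.

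\begin{Lem}\label{Energy}
There are constants $C_1,c_1>0$ with the following properties.
\begin{itemize}
\item[(i)] For every $\nu$, the norms of $\E(\tau,\tau')$ and $\E_0(\tau-\tau')$ on $\HH^\nu$ are at most $C_\nu e^{C_1(\tau-\tau')}$.
\item[(ii)] For every $j$, there is $\nu$ such that all solutions of $\hat P_0f=0$ satisfy
\begin{align*}
 \sup_K|\partial_x^jf(\tau)|_w\leq Ce^{(C_1-c_1j)\tau}\,\|\mathbf f(0)\|_{\HH^\nu},\qquad\tau\geq0 .
\end{align*}
\end{itemize}
\end{Lem}

The proof is given in the Appendix. It is essential that $C_1$ does not depend on $\nu$ or $j$. By (ii), high transverse derivatives decay, which reflects the spreading of light rays around $\gamma$. We now pass this decay down to the solution itself.

\begin{Prop}\label{Decay}
There is $\theta>0$ such that for every $\nu$ there is $\nu'$ with
\begin{align*}
 \|\E(\tau,\tau')\|_{\HH^{\nu'}\to\HH^\nu}\leq Ce^{-\theta(\tau-\tau')},\qquad\tau\geq\tau'\geq\tau_0 .
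\end{align*}
\end{Prop}

\begin{proof}
We begin with the prototype. Let $\hat P_0f=0$, and on $\widetilde\X$ put $\omega:=(\det G)^{1/4}\varrho^{-n/4}f$. In the coordinates $\alpha_1=\log|u|$ and $\alpha_2=\log|v|$, we have $Y_i=\partial_{\alpha_i}$ and $\tau=-\alpha_1-\alpha_2$. By (\ref{Rosen}),
\begin{align}\label{Hierarchy}
 2\,\partial_{\alpha_1}\partial_{\alpha_2}\big(\partial_x^j\omega\big)=\varrho\,G^{ik}\partial_i\partial_k\big(\partial_x^j\omega\big).
\end{align}
By (\ref{Weight}), $(\det w)^{1/4}\omega$ is $f$ times a positive periodic function of $\alpha_1$. So
\begin{align*}
 N_j(\tau):=\sup_K\,(\det w)^{1/4}\,|\partial_x^j\omega|_w
\end{align*}
is comparable to $\sup_K|\partial_x^jf(\tau)|_w$.

Fix a point with $r\leq2$ and $\tau>0$. Keeping $x$ fixed, apply d'Alembert's formula to (\ref{Hierarchy}) on the triangle
\begin{align*}
 \{\alpha_1'\geq\alpha_1,\quad\alpha_2'\geq\alpha_2,\quad\tau'\geq0\}.
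\end{align*}
On this triangle, (\ref{Weight}) gives $w'\geq e^{c(\tau-\tau')}w$. In particular, the triangle lies in $\{r\leq2\}$, and every transverse tensor $\Omega$ satisfies
\begin{align*}
 (\det w)^{1/4}|\Omega|_w\leq e^{-\theta_0(\tau-\tau')}(\det w')^{1/4}|\Omega|_{w'},\qquad\theta_0:=\frac{cn}{4}>0 .
\end{align*}
The segment of the triangle at time $\tau'$ has length proportional to $\tau-\tau'$. Using $\varrho G^{-1}\leq Cw$ for the right hand side of (\ref{Hierarchy}), we obtain
\begin{align*}
 N_j(\tau)\leq C(1+\tau)e^{-\theta_0\tau}\|\mathbf f(0)\|_{C^{j+1}}+C\int_0^\tau(\tau-\tau')e^{-\theta_0(\tau-\tau')}N_{j+2}(\tau')\,d\tau'.
\end{align*}
For a large even $j$, Lemma \ref{Energy} (ii) gives $N_j(\tau)\leq Ce^{-\theta_0\tau}\|\mathbf f(0)\|_{\HH^\nu}$. Descending in steps of two, we lose only powers of $1+\tau$. Hence, for some $\nu_0$,
\begin{align*}
 \sup_K|f(\tau)|\leq Ce^{-3\theta_0\tau/4}\,\|\mathbf f(0)\|_{\HH^{\nu_0}} .
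\end{align*}

On the slabs $[\tau,\tau+1]\times K$, interpolate between this bound and the bound $Ce^{C_1\tau}\|\mathbf f(0)\|_{\HH^{\nu'}}$ for the $H^{\nu'}$-norm, which follows from Lemma \ref{Energy} (i) and the equation. Since $C_1$ is independent of $\nu'$, the loss in the exponent tends to zero as $\nu'\to\infty$. Restricting to the slice, we find for every $\nu$ some $\nu'$ with
\begin{align}\label{PrototypeDecay}
 \|\E_0(\tau)\|_{\HH^{\nu'}\to\HH^\nu}\leq Ce^{-\theta_0\tau/2}.
\end{align}

It remains to treat the perturbation. Call $a\in\R$ admissible if for every $\nu$ there is $\nu'$ with $\|\E(\tau,\tau')\|_{\HH^{\nu'}\to\HH^\nu}\leq Ce^{a(\tau-\tau')}$. By Lemma \ref{Energy}, $C_1$ is admissible. In Duhamel's formula
\begin{align*}
 \E(\tau,\tau')=\E_0(\tau-\tau')+\int_{\tau'}^\tau\E_0(\tau-s)\big(\LL(s)-\LL_0\big)\E(s,\tau')\,ds ,
\end{align*}
the middle factor is $O(e^{-(s-\tau')/2})$. Together with (\ref{PrototypeDecay}), this shows that if $a$ is admissible, then so is every number larger than $\max(-\theta_0/2,\,a-1/2)$. After finitely many steps, $-\theta_0/4$ is admissible.
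\end{proof}

\subsection{Decay of bisolutions}

Let $S$ belong to a Hadamard state on $D$, and put
\begin{align*}
 R:=\hat S-\chi\hat H,\qquad R_0:=\hat S_0-\chi\hat H_0 .
\end{align*}
By (H3) and Proposition \ref{Region}, $R$ has any prescribed finite regularity near $\ZZ$ if $N$ is large. By Proposition \ref{ImageSum}, $R_0$ is smooth near $\ZZ$ and invariant under translations in $\tau$. The next result is a quantitative form of the Cauchy problem for bisolutions, Theorem 2.2 of \cite{L2020}.

\begin{Thm}\label{BisolutionDecay}
There is $\theta_1>0$ such that, given $\nu$, for large $N$ all derivatives of $R-R_0$ up to order $\nu$ are $O(e^{-\theta_1\tau})$ on $\ZZ$.
\end{Thm}

\begin{proof}
Since $S$ and $S_0$ are bisolutions, the difference $Q:=R-R_0$ satisfies
\begin{align}\label{BiEquation}
 \hat P_{(i)}Q=F_i:=\hat P_{0,(i)}(\chi\hat H_0)-\hat P_{(i)}(\chi\hat H)-(\hat P-\hat P_0)_{(i)}R_0,\qquad i=1,2 .
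\end{align}
By Proposition \ref{Parametrices} and (\ref{Perturbation}), any prescribed number of derivatives of $F_i$ is $O(e^{-\tau/4})$ on $\ZZ$ if $N$ is large.

Consider the four Cauchy data
\begin{align*}
 \mathbf q(\tau):=\big(\partial_\tau^a\partial_{\tau'}^bQ\big|_{\tau'=\tau}\big)_{a,b\in\{0,1\}}
\end{align*}
on $K\times K$. Write both equations (\ref{BiEquation}) in first order form and add them at $\tau'=\tau$. This gives
\begin{align*}
 \partial_\tau\mathbf q=\big(\LL(\tau)\otimes1+1\otimes\LL(\tau)\big)\mathbf q+\mathbf F(\tau).
\end{align*}
Here $\mathbf F$ consists of the values of $F_1,\partial_{\tau'}F_1,F_2,\partial_\tau F_2$ on $\ZZ$, multiplied by functions that are bounded with all derivatives. Differentiating $\big(\E(\tau,s)\otimes\E(\tau,s)\big)\mathbf q(s)$ in $s$ yields
\begin{align*}
 \mathbf q(\tau)=\big(\E(\tau,\tau_0)\otimes\E(\tau,\tau_0)\big)\mathbf q(\tau_0)+\int_{\tau_0}^\tau\big(\E(\tau,s)\otimes\E(\tau,s)\big)\mathbf F(s)\,ds .
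\end{align*}

By Proposition \ref{Decay}, for every $\mu$ there is $\mu'$ such that $\E(\tau,s)\otimes\E(\tau,s)$ maps $\HH^{\mu'}\otimes\HH^{\mu'}$ to $\HH^\mu\otimes\HH^\mu$ with norm at most $Ce^{-2\theta(\tau-s)}$. These are Hilbert tensor products. The first contains the data of class $C^{2\mu'+2}$, and the second embeds into $H^\mu(K\times K)$. Thus, for $0<\theta_1<\min(2\theta,\frac14)$ and large $N$,
\begin{align*}
 \|\mathbf q(\tau)\|_{H^\mu(K\times K)}=O(e^{-\theta_1\tau}).
\end{align*}
For large $\mu$, the Sobolev embedding bounds the required spatial derivatives of $\mathbf q$. Higher time derivatives of $Q$ are expressed through these and the $F_i$ by (\ref{BiEquation}).
\end{proof}

The state enters this proof only through $\mathbf q(\tau_0)$, whose contribution decays.

\subsection{The stress-energy tensor}

We can now read off the behaviour of the renormalised observables.

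\begin{Thm}\label{MainTheorem}
Let $(M,g)$ be a smooth spacetime of dimension $d=n+2\geq3$, and let $\gamma$ be a blue-shifted fountain on the future Cauchy horizon of a closed acausal hypersurface with Cauchy development $D$. Let $c$ be a smooth curve with $c(0)=p\in\gamma$ and $\kappa:=-g(\dot c(0),\ell)>0$. Then $c(t)\in D$ for small $t<0$. For all $m^2,\xi\in\R$ and every Hadamard state of $P$ on $D$,
\begin{align*}
 \lim_{t\uparrow0}\,(2\kappa|t|)^{\frac{d-2}{2}}\,\langle\phi^2\rangle_{c(t)}&=\mathcal A(p),\\
 \lim_{t\uparrow0}\,(2\kappa|t|)^{\frac{d+2}{2}}\,\langle T\rangle_{c(t)}&=-d(d-2)\,\big(\mathcal B(p)+\xi\mathcal A(p)\big)\;\ell^\flat\otimes\ell^\flat ,
\end{align*}
where $\mathcal A$ and $\mathcal B$ are the series (\ref{Coefficients}).
\end{Thm}

\begin{proof}
By Theorem \ref{BisolutionDecay}, $\e^n\delta_\e^*(S-H)$ converges to $S_0-H_0$ as $\e\to0$. The convergence is uniform on the diagonal of $K\times K$ and includes derivatives up to order two. Apart from the local terms, the expressions (\ref{Renormalised}) are unchanged if $g$ is multiplied by a constant and $m^2$ divided by it. Hence $\e^n\delta_\e^*\langle T\rangle$ is given by the same expression, formed with $g_\e$, the pulled back connection, the squared mass $\e^2m^2$ and the kernel $\e^n\delta_\e^*(S-H)$. The local terms contribute $O(\e^n)$, because they are smooth across $\gamma$. Proposition \ref{PenroseLimit} therefore gives
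\begin{align}\label{ScalingLimit}
 \e^n\delta_\e^*\langle\phi^2\rangle\longrightarrow\Phi_0,\qquad \e^n\delta_\e^*\langle T\rangle\longrightarrow T_0\qquad\text{uniformly on }K .
\end{align}

Let $p=\gamma(u)$. At $p$, we have $|u|\,dv=-\ell^\flat$. Along $c$, it follows that $\varrho=\kappa|t|+O(t^2)$, $x=O(t)$ and $r^2=O(|t|)$ as $t\uparrow0$. So $c(t)\in\RR\subset D$. With $\e^2=\varrho(c(t))$, we can write $c(t)=\delta_\e(p_t)$, where $p_t\in K$ converges to the point $(u,1/u,0)$. The first limit now follows from (\ref{ScalingLimit}) and (\ref{PrototypeValues}).

The pullback $\delta_\e^*$ multiplies $dv\otimes dv$ by $\e^4$ and all other coordinate tensors by $\e^j$ with $j\leq3$. Hence all components of $\langle T\rangle_{c(t)}$ except the $vv$-component are $O(\e^{-n-3})$, and they do not contribute to the limit. For the $vv$-component, we use
\begin{align*}
 (2\varrho)^2\,dv\otimes dv=4v^2\,\ell^\flat\otimes\ell^\flat
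\end{align*}
in the limit, together with (\ref{PrototypeValues}) and $n(n+2)=d(d-2)$.
\end{proof}

\begin{Cor}\label{Protection}
Assume in addition that $\xi\geq0$ and that $E$ has trivial holonomy around $\gamma$, as is the case for the ordinary real scalar field. Then the following hold for every Hadamard state on $D$.
\begin{itemize}
\item[(i)] Along every timelike curve reaching $\gamma$ at proper time $t=0$, the energy density $\langle T\rangle(\dot c,\dot c)$ is asymptotic to $-C|t|^{-(d+2)/2}$ with $C>0$.
\item[(ii)] The tensor $\langle T\rangle$ is not integrable on $D\cap\mathcal U$ for any neighbourhood $\mathcal U$ of a point of $\gamma$.
\item[(iii)] The semiclassical Einstein equation cannot hold on $D$ if its source is $\langle T\rangle$ plus classical matter whose stress-energy tensor is bounded near $\gamma$. This remains true with a cosmological constant and higher curvature terms.
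\end{itemize}
\end{Cor}

\begin{proof}
All terms of (\ref{Coefficients}) are positive, which gives (i). For (ii), choose a small open set $W\subset K$ around $(u,1/u,0)$ on which $T_0(\partial_v,\partial_v)$ is bounded away from zero. The set $\bigcup_{\e/2<\e'<\e}\delta_{\e'}W$ has volume comparable to $\e^{n+2}$. By (\ref{ScalingLimit}), $|\langle T\rangle(\partial_v,\partial_v)|$ is comparable to $\e^{-n-4}$ on it, so the integral over this set is unbounded as $\e\to0$. For (iii), note that all other terms in the equation are bounded near $\gamma$.
\end{proof}

\begin{Rmk}
On four-dimensional Misner space, $G$ is constant and $\Delta_k=1$. For the conformally coupled real scalar field, we get
\begin{align*}
 \mathcal B+\tfrac16\mathcal A=\frac1{24\pi^2}\sum_{k\geq1}\frac{2+\cosh kh}{(\cosh kh-1)^2},
\end{align*}
the series found by Hiscock and Konkowski \cite{HK1982} for their particular state. It thus governs the leading term in every Hadamard state. A two-point function with vanishing stress-energy tensor, such as the one in \cite{LG1998}, cannot be that of a Hadamard state on the whole chronological region.
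\end{Rmk}

The theorem also explains the other examples from the introduction. For a charged field, $O$ is a rotation by some angle $\vartheta$, and $\tr(O^k)=2\cos k\vartheta$. If $\xi\geq0$, then $\mathcal B(p)+\xi\mathcal A(p)$ is a non-zero real analytic function on the circle. So cancellations like the one in \cite{S1997} can occur for only finitely many angles. The examples of \cite{K1996} are two-dimensional. In that case, the exponent $\theta_0=cn/4$ vanishes, because there are no transverse directions into which the initial data could disperse.

Two cases of Hawking's prediction remain open. If $h=0$, the quantity $\varrho$ is no longer reduced by a fixed factor on each circuit, and a different scaling is needed. Moreover, Chru\'sciel and Isenberg \cite{CI1994} showed that the generators of a compactly generated horizon can have more complicated past limit sets than closed orbits. Our argument does not apply to those.

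\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

\subsection*{A\quad Proof of Lemma \ref{Energy}}

We commute the equation with transverse derivatives, each of which improves the energy estimate. This is analogous to the red-shift commutation of Dafermos and Rodnianski \cite{DR2013}. We treat $\hat P$. For $\hat P_0$, all terms carrying a factor $e^{-\tau/2}$ are absent.

For a section $f$, the transverse derivative $\partial_x^jf$ is a section of a flat bundle with fibre metric $w_j:=\mathrm{id}\otimes w^{\otimes j}$. All operators act on its sections componentwise on $\widetilde\X$. The bundle, its connection and its metric are invariant under $\Theta$ and the dilations, so they have bounded geometry on $\RR$. By (\ref{Weight}), as quadratic forms,
\begin{align}\label{WeightGain}
 Y_1w_j\geq cj\,w_j,\qquad Y_2w_j\geq cj\,w_j .
\end{align}

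For a section $\varphi=(\varphi_I)$ of this bundle, put $|\varphi|_1^2:=|\varphi|^2+|Y_1\varphi|^2+|Y_2\varphi|^2+|\partial_x\varphi|^2$ and
\begin{align*}
 \mathcal T_{IJ}:=\tfrac12\big(d\varphi_I\otimes d\varphi_J+d\varphi_J\otimes d\varphi_I\big)-\tfrac12\hat g\,\big(\hat g(d\varphi_I,d\varphi_J)+\varphi_I\varphi_J\big).
\end{align*}
On two future directed causal vectors, $\mathcal T_{IJ}$ is a positive semi-definite matrix in $I,J$. The field $Y:=-Y_1-Y_2$ is future directed and uniformly timelike. Let $e[\varphi](\tau)$ be the flux of the current $-w_j^{IJ}\mathcal T_{IJ}(Y,\cdot)^\sharp$ through $\{\tau\}\times K$. It is comparable to $\int_K|\varphi|_1^2$, with constants independent of $j$. The outgoing flux through the spacelike boundary $\{r=2\}$ is non-negative.

In the divergence of the current, the terms in which the derivative does not fall on $w_j$ are bounded by $C(|\varphi|_1^2+|\hat P\varphi|^2)$. The constant is independent of $j$, as one sees by diagonalising $w$ at the given point. The form $w_j$ depends only on $\alpha_1$ and $\alpha_2$, whose $\hat g_0$-gradients are the future directed null fields $-Y_2$ and $-Y_1$. For $\hat g_0$, the remaining term is therefore
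\begin{align*}
 -(Y_1w_j)^{IJ}\,\mathcal T_{IJ}(Y,-Y_2)-(Y_2w_j)^{IJ}\,\mathcal T_{IJ}(Y,-Y_1)\leq-cj\,w_j^{IJ}\,\mathcal T_{IJ}(Y,Y),
\end{align*}
where we used (\ref{WeightGain}). For $\hat g$, there is an additional error of size $C_je^{-\tau/2}|\varphi|_1^2$. The divergence theorem gives
\begin{align}\label{BasicEnergy}
 \frac{d}{d\tau}\,e[\varphi]\leq\big(C_0-2c_1j+C_je^{-\tau/2}\big)\,e[\varphi]+C_0\,\|\hat P\varphi\|_{L^2(K)}^2 ,
\end{align}
with $C_0,c_1>0$ independent of $j$.

Next, (\ref{Rosen}) yields
\begin{align*}
 \hat P_0=2\big(Y_1-\tfrac n4\big)\big(Y_2-\tfrac n4\big)+\tfrac12(Y_1\log\det G)\big(Y_2-\tfrac n4\big)-\varrho\,G^{ik}\partial_i\partial_k .
\end{align*}
The fields $Y_1,Y_2,\partial_i$ commute with each other, and $\partial_i$ commutes with $\hat P_0$. The commutator of $\hat P_0$ with $Y_1$ or $Y_2$ is the sum of a first order operator and a purely transverse second order operator. Its coefficients are invariant, hence bounded with all derivatives.

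Let $\hat Pf=0$, and let $\varphi_{j,l}$ be the collection of all $Y_1^aY_2^b\partial_x^jf$ with $a+b=l$. A purely transverse second derivative of $\varphi_{j,l'}$ is a first derivative of $\varphi_{j+1,l'}$. Thus, for $j+l\leq\nu$, the commutation relations and (\ref{Perturbation}) give
\begin{align}\label{Commuted}
 |\hat P\varphi_{j,l}|\leq C_\nu\sum_{l'<l}\big(|\varphi_{j,l'}|_1+|\varphi_{j+1,l'}|_1\big)+C_\nu e^{-\tau/2}\sum_{j'+l'\leq\nu}|\varphi_{j',l'}|_1 .
\end{align}

For $0<\eta<1$, define
\begin{align*}
 e_\nu:=\sum_{j+l\leq\nu}\eta^l\,e[\varphi_{j,l}].
\end{align*}
The first sum in (\ref{Commuted}) involves only $l'<l$ and total orders at most $\nu$. It therefore contributes at most $C_\nu\eta\,e_\nu$ to the derivative of $e_\nu$. Choosing $\eta$ small in terms of $\nu$, we obtain from (\ref{BasicEnergy})
\begin{align*}
 \frac{d}{d\tau}\,e_\nu\leq\big(C_0+1+C_\nu'e^{-\tau/2}\big)\,e_\nu .
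\end{align*}
By the equation, $e_\nu$ is comparable to $\|\mathbf f\|_{\HH^\nu}^2$, uniformly in $\tau$. Since $e^{-\tau/2}$ is integrable, Gronwall's inequality proves (i) with $C_1=(C_0+1)/2$.

For the prototype, the second sum in (\ref{Commuted}) is absent, and the first never lowers the index $j$. We may therefore restrict the sum defining $e_\nu$ to $j\geq j_0$. The restricted energy satisfies the same differential inequality with the constant $2(C_1-c_1j_0)$. It controls $\nu-j_0+1$ derivatives of $\partial_x^{j_0}f$ in $L^2(K)$, so for large $\nu$ the Sobolev embedding proves (ii). \qed

\end{document}
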